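\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newenvironment{pf}{\par\smallskip\noindent\emph{Proof.}}{\hfill$\square$\par\medskip}
\def\Q{{\mathbb Q}}\def\Z{{\mathbb Z}}\def\R{{\mathbb R}}\def\C{{\mathbb C}}
\def\cM{{\mathscr M}}\def\cD{{\mathscr D}}\def\cH{{\mathscr H}}
\def\cE{{\mathscr E}}\def\cL{{\mathscr L}}\def\cO{{\mathscr O}}
\def\cW{{\mathcal W}}\def\cY{{\mathcal Y}}\def\cB{{\mathcal B}}
\def\dR{{\mathrm{dR}}}\def\et{{\mathrm{\acute et}}}\def\syn{{\mathrm{syn}}}
\def\reg{{\mathrm{reg}}}\def\ord{{\mathrm{ord}}}\def\Eis{{\mathrm{Eis}}}
\def\Sym{{\mathrm{Sym}}}\def\Fil{{\mathrm{Fil}}}\def\Tr{{\mathrm{Tr}}}
\def\Iw{{\mathrm{Iw}}}\def\cor{{\mathrm{cor}}}\def\ot{\otimes}

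\begin{document}
\title{The $p$-adic Beilinson formula for elliptic curves over $\Q$
and elliptic modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the identity predicted by the $p$-adic Beilinson conjecture, as formulated
by Asakura and Chida after Perrin-Riou, for every elliptic curve over $\Q$ and every
newform of weight at least two, at every integer $-n\leq 0$.
A single integral motivic class serves for all $p$. The result covers the critical
slope and the primes of multiplicative reduction. For fixed $p$, the two sides are
non-zero for all but finitely many $n$.
\end{abstract}

\section{Introduction}
Let $E$ be an elliptic curve over $\Q$ and let $n\geq0$. Beilinson's theorem on
modular curves \cite{Bei} expresses $L'(E,-n)$ as a rational multiple of the
regulator of a class $\xi\in H^2_\cM(E,\Q(n+2))_\Z$. Perrin-Riou \cite{PR2}
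conjectured that the same class and the same rational number compute a value of the
$p$-adic $L$-function. Asakura and Chida \cite[Conjecture 3.3]{AC} fixed all the
normalizations. Their conjecture asks, for a good prime $p$ and a root $\gamma$ of
$X^2-a_pX+p$, for a non-zero $\xi$ such that
\begin{equation}\label{conj}
\frac{L_{p,\gamma}(E,\omega^{-n-1},-n)}{R_{p,\gamma}(\xi)}
=\pm\frac{L'(E,-n)}{R_\infty(\xi)} .
\end{equation}
The regulators $R_\infty$ and $R_{p,\gamma}$ are recalled in \S\ref{reg-sect}.
They proved \eqref{conj} for one curve of conductor $24$, with $n=0$ and
$\ord_p(\gamma)<1$ (\cite[Theorem 1.2]{AC}), and tested other curves numerically.
We understand \eqref{conj} as the equality of the cross products. This is also what
their proof gives, since it does not address the non-vanishing of the $p$-adic terms.

\medskip

In this paper we prove the conjecture in this sense.

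\begin{thm}\label{intro1}
Let $E$ be an elliptic curve over $\Q$ and $n\geq 0$. There is
$\xi\in H^2_\cM(E,\Q(n+2))_\Z$, independent of $p$ and $\gamma$, such that
\[
L'(E,-n)=R_\infty(\xi)\neq0,\qquad
L_{p,\gamma}(E,\omega^{-n-1},-n)=\pm R_{p,\gamma}(\xi)
\]
in each of the following cases.
\begin{enumerate}
\item $E$ has good reduction at $p$ and $\ord_p(\gamma)<1$.
\item $E$ has good reduction at $p\neq2$, $\ord_p(\gamma)=1$, and the
$p$-stabilization attached to $\gamma$ is not $\theta$-critical.
\item $E$ has multiplicative reduction at $p$ and $\gamma=a_p$.
\end{enumerate}
\end{thm}
The first two cases contain the whole range of \cite[Conjecture 3.3]{AC}, and the
third responds to the question on bad reduction in \cite[Remark 3.2]{AC}.
Theorem \ref{intro1} is a special case of Theorem \ref{main}, which treats newforms
of any weight $\geq 2$, level and character, twisted by any character of $p$-power
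conductor. That theorem also gives \cite[Conjecture 3.1]{AC}, after the corrections
in Remark \ref{compare}.

We do not prove that the $p$-adic terms are always non-zero, which is what is needed
to read \eqref{conj} as an equality of quotients. In that direction we show the
following.

\begin{thm}\label{intro2}
\begin{enumerate}
\item Fix $E$, $p$ and $\gamma$ as in Theorem \ref{intro1}. Then
$R_{p,\gamma}(\xi)\neq0$ for all but finitely many $n$. The same holds for newforms.
\item Fix $E$ and let $p\to\infty$, with $\ord_p(\gamma)<1$. There are at least
$(\frac12-o(1))p$ residue classes modulo $p-1$ such that $R_{p,\gamma}(\xi)\ne0$ for
every $n\geq0$ in these classes.
\end{enumerate}
\end{thm}

Several parts of Theorem \ref{main} were known. For $n=0$, Brunault \cite{Br}
computed the $p$-adic regulator of a Beilinson--Kato element. His formula carries
the factor $L(E,1)\prod_{l|N}(1-a_l)$, which can vanish (see \cite[Remark 5.1]{AC}).
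Syntomic computations at good primes are due to Niklas \cite{Ni}, to
Bertolini--Darmon \cite{BD} in weight two, and to Bannai--Kings \cite{BK} in the
ordinary CM case. The closest work is Gealy's thesis \cite{Ge}. Under local and
global conditions on the modular form, he computes the Beilinson regulators of
products of Eisenstein symbols and compares their \'etale realizations with Kato's
Euler system \cite{Ka}. Rodrigues Jacinto \cite{RJ} used this to interpret $p$-adic
$L$-values at negative integers, at good primes and for sufficiently ramified twists.
When Gealy's conditions hold, the formula at good primes of small slope is in
substance contained in these two works.

We follow their route through Kato's Euler system and add three things.
\begin{itemize}
\item We compute the Beilinson regulator exactly, with no condition on the form, by
unfolding both Eisenstein series at once (Proposition \ref{unfold}).
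\item We prove that the classes are integral for every weight and level
(Proposition \ref{integral}). For $K_2$ of modular curves see \cite{SS}.
\item We treat split multiplicative primes for $n=0$ (Proposition \ref{split}).
Here the specialization of Kato's element is zero, and the usual argument only
gives $0=0$.
\end{itemize}
For the critical slope we quote the comparison between Kato's $p$-adic $L$-function
and that of Pollack--Stevens. It is published for $p\geq5$ in \cite{BB}. For $p=3$,
and only there, we rely on Hansen's preprint \cite{Ha}.

\medskip

In \S\ref{pL-sect} we fix the normalizations and state the general theorem.
The motivic class is constructed in \S\ref{Eis-sect}. Its Beilinson regulator is
computed in \S\ref{real-sect} and its $p$-adic regulators in \S\ref{padic-sect}.
Theorem \ref{intro2} is proved in \S\ref{nv-sect}. As in \eqref{conj}, we do not keep
track of overall signs.

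\section{$p$-adic $L$-functions and regulators of modular forms}\label{pL-sect}
\subsection{Setting and notation}
We fix embeddings of $\overline\Q$ into $\C$ and into each $\overline\Q_p$.
Put $\zeta_m=e^{2\pi i/m}$ and let $\sigma_b$ be the automorphism
$\zeta_m\mapsto\zeta_m^b$. Let $f=\sum a_dq^d$ be a newform of weight $k+2\geq2$,
level $N$, character $\chi_f$ and coefficient field $F$. Let $f^*$ be its complex
conjugate. Put
\[
P_l(X)=1-a_lX+\chi_f(l)l^{k+1}X^2,\qquad L(f,\chi,s)=\sum_d a_d\chi(d)d^{-s},
\]
where $\chi_f(l)=0$ for $l|N$.

Let $Y_1(N)$ classify elliptic curves with a point of order $N$. Let $W$ be the
smooth projective Kuga--Sato variety of dimension $k+1$ over $X_1(N)$, and $\Pi_k$
Scholl's projector \cite{Sc1}. For $N\leq4$ we take invariants at a full level
divisible by $N$, as in \cite{Ka}. We write $\cH$ for the relative first homology of
an elliptic curve, so that $\wedge^2\cH=\Q(1)$ and $\cH=\cH^\vee(1)$.

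Let $V(f)$ and $V=V(f^*)$ be the $f$-part and the $f^*$-part of $\Pi_kH^{k+1}(W)$.
Poincar\'e duality gives $\langle\ ,\ \rangle:V\times V(f)\to F(-k-1)$.
We also view $V(f)$ as a subspace of $H^1_c(Y_1(N),\Sym^k\cH^\vee)$, and $V$ as the
dual quotient of $H^1(Y_1(N),\Sym^k\cH^\vee)$. The realizations of $V$ are denoted
by $V_B$, $V_\dR$ and $V_p$. The last has coefficients in a sufficiently large finite
extension $K$ of $\Q_p$. Fix $F$-bases $u^\pm$ of the eigenspaces $V_B^\pm$ of the
infinite Frobenius $F_\infty$, and $\eta$ of $\Fil^{k+1}V_\dR$. Define the periods by
\[
\eta=(2\pi i)^k(\Omega^+u^++\Omega^-u^-).
\]

\subsection{$p$-adic $L$-functions}
A {\it refinement} at $p$ is a number $\gamma\neq0$ such that
$P_p(X)=(1-\gamma X)(1-\gamma'X)$. Thus $\gamma=a_p$ and $\gamma'=0$ if $p|N$.
We call $\gamma$ {\it admissible} if
\begin{itemize}
\item $\ord_p(\gamma)<k+1$, or
\item $\ord_p(\gamma)=k+1$, $p\nmid 2N$, and the $p$-stabilization $f_\gamma$ is not
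$\theta$-critical.
\end{itemize}
Let $v_\gamma\in D_{\mathrm{crys}}(V(f)_p)$ be an eigenvector of the Frobenius $\Phi$
with eigenvalue $\gamma$ (\cite{Sc1}, \cite{Sa}). If $\gamma$ is admissible, then
$v_\gamma\notin\Fil^1$, that is, $\langle\eta,v_\gamma\rangle\neq0$. This follows from
weak admissibility in the first case. In the second it follows from the local
indecomposability of $V(f)_p$ (\cite[\S2]{Bel}).

For a primitive character $\chi$ of conductor $p^\nu$, with Gauss sum $\tau(\chi)$,
put
\[
{\mathcal E}_\gamma(\chi,s)=\begin{cases}
(1-\gamma'p^{-s})(1-\gamma^{-1}p^{s-1})&\nu=0,\\
(p^s/\gamma)^\nu\,\tau(\chi)^{-1}&\nu>0,\end{cases}
\qquad \epsilon(\chi,s)=(-1)^{k+1-s}\chi(-1).
\]
For admissible $\gamma$, let $\mu_\gamma$ be the distribution on $\Z_p^\times$
constructed from modular symbols in \cite{AV}, \cite{Vi}, \cite{MTT}, or in \cite{PS}
for the critical slope. With $\omega$ the Teichm\"uller character, the $p$-adic
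$L$-function at an integer $s$ is
\[
L_{p,\gamma}(f,\chi^{-1}\omega^{s-1},s)=\int_{\Z_p^\times}\chi^{-1}(x)x^{s-1}d\mu_\gamma .
\]
It is normalized so that, for $1\leq s\leq k+1$,
\begin{equation}\label{interp}
L_{p,\gamma}(f,\chi^{-1}\omega^{s-1},s)
={\mathcal E}_\gamma(\chi,s)\frac{(s-1)!}{(-2\pi i)^{s-1}}
\frac{L(f,\chi,s)}{\Omega^{\epsilon(\chi,s)}} .
\end{equation}
We shall use the following theorem of Jacquet--Shalika ($k\geq1$) and Rohrlich
($k=0$); see \cite[Theorem 13.5]{Ka}.
\begin{description}
\item[(NV)] Among the primitive characters $\psi$ unramified outside a given finite
set of primes, only finitely many satisfy $L(f,\psi,k+1)=0$.
\end{description}

\subsection{Regulators and the main theorem}\label{reg-sect}
Fix $n\geq0$ and a primitive character $\chi$ of conductor $m=p^\nu$, $\nu\geq0$.
Put $r=k+n+2$, $\epsilon=\epsilon(\chi,-n)$ and
\[
H_\cM=\Pi_kH^{k+2}_\cM(W\ot\Q(\zeta_m),\Q(r))_\Z\ot F(\chi),
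\]
where the subscript $\Z$ denotes Scholl's integral part \cite{Sc2}.
Let $\xi\in H_\cM$ satisfy $\sigma_b\xi=\chi(b)^{-1}\xi$. We use the multiplicative
regulators given by the Chern character, and project them to $V$. Chern classes would
multiply all regulators by one rational number. The projections depend only on the
restriction of $\xi$ over $Y_1(N)$.

The Beilinson regulator at the fixed complex place has values in
$V_B\ot\R(r-1)$. Extending scalars, we define $R_\infty(\xi)$ by
\[
\reg_\cD(\xi)=(2\pi i)^{r-1}R_\infty(\xi)\,u^\epsilon .
\]

The \'etale regulator $\reg_\et(\xi)$ lies in $H^1(\Q(\zeta_m),V_p(r))$.
Let $\gamma$ be a refinement. The Bloch--Kato exponential
\[
\exp:\Q_p(\zeta_m)\ot_{\Q_p} D_\dR(V_p)\longrightarrow H^1(\Q_p(\zeta_m),V_p(r))
\]
is injective, because $\Fil^rV_\dR=0$ and the Frobenius weights of $V_p(r)$ are
negative. By local duality and the Euler characteristic formula, its cokernel has the
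dimension of $H^0(\Q_p(\zeta_m),V(f)_p(-n))$, and likewise on each eigenspace.
By \cite{Sa}, a crystalline Frobenius eigenvalue of $V(f)_p$ over $\Q_p(\zeta_m)$ has
absolute value $p^{(k+1)/2}$, unless $f$ is an unramified twist of the Steinberg
representation at $p$. In the latter case the only eigenvalue is $\gamma$, it occurs
over $\Q_p$, and $|\gamma|=p^{k/2}$. Hence $\exp$ is bijective on the eigenspace
containing $\reg_\et(\xi)$, except when
\begin{equation}\label{exc}
k=n=0,\qquad \chi=1,\qquad\gamma=1 .
\end{equation}
If $\reg_\et(\xi)$ is in the image of $\exp$, let
$\log(\xi)\in V_\dR\ot_F\overline\Q_p$ be the vector given by its preimage. For
admissible $\gamma$ put
\[
R_{p,\gamma}(\xi)=\frac{(-1)^n}{n!}\,{\mathcal E}_\gamma(\chi,-n)\,
\frac{\langle\log(\xi),v_\gamma\rangle}{\langle\eta,v_\gamma\rangle}.
\]

\begin{thm}\label{main}
There is $\xi\in H_\cM$ with $\sigma_b\xi=\chi(b)^{-1}\xi$ and
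$R_\infty(\xi)=L'(f,\chi,-n)$ which has the following property. For every admissible
refinement $\gamma$ at $p$, the class $\reg_\et(\xi)$ is in the image of $\exp$, and
\[
L_{p,\gamma}(f,\chi^{-1}\omega^{-n-1},-n)=\pm R_{p,\gamma}(\xi).
\]
If $\chi=1$, then one class $\xi$ has this property for all primes $p$.
\end{thm}
Note that $L'(f,-n)\neq0$ by the functional equation.

\begin{rem}\label{compare}\upshape
Suppose that $p\nmid N$ and $\chi=1$. Then $\reg_\syn=(1-p^{-r}\Phi)\log$ by
\cite[Proposition 9.11]{Bes}, and
$\langle\Phi x,v_\gamma\rangle=p^{k+1}\gamma^{-1}\langle x,v_\gamma\rangle$. Therefore
\[
R_{p,\gamma}(\xi)=\frac{(-1)^n}{n!}\bigl(1-\chi_f(p)p^{k+1+n}\gamma^{-1}\bigr)
\frac{\langle\reg_\syn(\xi),v_\gamma\rangle}{\langle\eta,v_\gamma\rangle}.
\]
For elliptic curves this is the definition in \cite[\S3.4]{AC}. In higher weight two
corrections to \cite[\S3.3]{AC} are needed. The Euler factor is printed there as
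$1-p^{1+n}\gamma^{-1}$ for all $k$; it should be the one above, in agreement with
\eqref{interp}. Also, the auxiliary Betti class in their definition of $R_\infty$ must
pair non-trivially with $u^\epsilon$, and then their $R_\infty$ is ours.
We label all signs by the action of $F_\infty$, as in \cite{Ka}.
\end{rem}

\section{Eisenstein classes and integral elements}\label{Eis-sect}
\subsection{Eisenstein classes}
For $3\leq M$ and $M|L$, let $Y(M,L)$ be the curve over $\Q$ classifying triples
$(E,e_1,e_2)$, where $(e_1,e_2)$ embeds $\Z/M\times\Z/L$ into $E$. Put
$Y(L)=Y(L,L)$. The {\it standard component} of $Y(M,L)(\C)$ consists of the triples
$(\C/(\Z\tau+\Z),\tau/M,1/L)$. The Weil pairing makes $Y(M,L)$ a scheme over
$\Q(\zeta_M)$; we normalize it to be $\zeta_M$ on the standard component.

For $d$ prime to $M$, the correspondence $T(d)$ sends $(E,e_1,e_2)$ to the sum of the
$(E/C,e_1,e_2)$, where $C$ runs over the subgroups of order $d$ meeting
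$\langle e_1,e_2\rangle$ trivially. We write $T(d)_*$ for the push-forward, with the
isogenies acting on $\cH$. Its adjoint $T(d)^*$ is the usual Hecke operator. For $d$
prime to $L$ put $\langle d\rangle(E,e_1,e_2)=(E,de_1,de_2)$.

For an elliptic curve $\cE$ over a regular scheme $S$, the group
$H^i_\cM(S,\Sym^j\cH(h))$ is the usual direct summand of
$H^{i+j}_\cM(\cE^j,\Q(h+j))$. We identify $\Sym^j$ with the symmetric tensors and
write $x^j=x^{\ot j}$. For $(c,6)=1$, let ${}_c\theta$ be the norm compatible function
on $\cE$ with divisor $c^2(0)-\cE[c]$ (\cite[Proposition 1.3]{Ka}).

\begin{thm}[Beilinson, Beilinson--Levin, Huber--Kings, Kings]\label{Eis}
Let $S$ be regular of finite type over $\Z$ or $\Q$, and let $t$ be a torsion section
of $\cE$ disjoint from the zero section. There are classes
$\Eis^j(t)\in H^1_\cM(S,\Sym^j\cH(1))$ for $j\geq0$, compatible with base change.
Over modular curves in characteristic zero they have the following properties.
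\begin{enumerate}
\item $\Eis^0(t)$ is the Siegel unit $g_t$.
\item Write the curve as $\C/(\Z\tau+\Z)$ and $t=t'\tau+t''$. Let $\kappa$ be the
linear form $(x'\tau+x'')^j\mapsto (x')^j$ on $\Sym^j\cH$. The residue of
$\kappa(\Eis^j(t))$ at $i\infty$, relative to $2\pi i\,d\tau$, is
$B_{j+2}(\{t'\})/(j+2)$.
\item If $Mt=0$ and $c\equiv1\bmod 6pM$, then in $p$-adic \'etale cohomology
\[
(c^2-c^{-j})M^j\,\Eis^j(t)=\pm\varprojlim_h\sum_{p^hs=t}{}_c\theta(s)\ot(Ms)^j .
\]
Here $Ms\in\cE[p^h]$, the sum is the trace of a Kummer class, and the sign depends
only on $j$.
\end{enumerate}
\end{thm}
The classes are obtained by pulling back the motivic polylogarithm along $t$ and
contracting. See \cite[\S6]{BL}, and \cite{HK} for the polylogarithm over a general
base. For (2) and (3) see \cite{Ki} and \cite[\S4]{KLZ}. We have divided the classes of
\cite{KLZ} by the $j$-th power of the level.

Since ${}_c\theta$ is compatible with norms under isogenies of degree prime to $c$,
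(3) gives, for every isogeny $\lambda$, the relation
\begin{equation}\label{distr}
\Eis^j(t)=\sum_{\lambda(s)=t}\lambda_*\Eis^j(s)
\end{equation}
in \'etale cohomology. We check such relations on a finite \'etale cover where all the
points are defined. This suffices because the coefficients are $\Q_p$-vector spaces.

Using the contraction $x^{k+n}\ot y^n\mapsto(x\wedge y)^nx^k$, define
\[
\xi_{M,L}=M^{k+n}L^n\,\Eis^{k+n}(e_1)\cup\Eis^n(e_2)
\in H^2_\cM(Y(M,L),\Sym^k\cH(n+2)).
\]
Classes of this kind were introduced in \cite{Bei}, \cite{DS} and \cite{Ge}.

\begin{lem}\label{norm}
In $p$-adic \'etale cohomology, the trace of $\xi_{Mp,Lp}$ to $Y(M,L)$ is $\xi_{M,L}$
if $p|M$. If $p\nmid M$, it is
\[
\bigl(1-p^nT(p)_*+p^{k+1+2n}\langle p\rangle_*\bigr)\xi_{M,L},
\]
where the last term is omitted when $p|L$.
\end{lem}
\begin{pf}
The trace is the sum of $(Mp)^{k+n}(Lp)^n\Eis^{k+n}(s_1)\cup\Eis^n(s_2)$ over the
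pairs such that $ps_i=e_i$ and $(Ms_1,Ls_2)$ is a basis of $E[p]$. For a subgroup
$D\subset E[p]$, let $\Sigma_D$ be the same sum over the pairs such that $ps_i=e_i$
and $Ms_1,Ls_2\in D$. By \eqref{distr}, $\Sigma_{E[p]}=\xi_{M,L}$. If $p|M$, every
pair gives a basis and we are done.

Let $p\nmid M$. By inclusion and exclusion the trace is
$\Sigma_{E[p]}-\sum_{|D|=p}\Sigma_D+p\Sigma_0$. For $|D|=p$, factor multiplication by
$p$ as $E\to E/D\xrightarrow{\lambda}E$. The pairs in $\Sigma_D$ are the lifts of the
pairs $(t_1,t_2)$ in $E/D$ with $\lambda(t_i)=e_i$ and $Mt_1=Lt_2=0$. Apply
\eqref{distr} to $E\to E/D$, and note that $\lambda$ acts on $\wedge^2\cH$ by $p$.
This gives $\sum_{|D|=p}\Sigma_D=p^nT(p)_*\xi_{M,L}$. Finally $\Sigma_0$ is empty if
$p|L$, and is $p^{k+2n}\langle p\rangle_*\xi_{M,L}$ otherwise.
\end{pf}

\subsection{Integrality}
\begin{prop}\label{integral}
Suppose that $M$ has two distinct odd prime factors. Let $l\equiv1\bmod L$ be a prime,
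and let $W(L)$ be the Kuga--Sato variety over $X(L)$. Then the class
$\xi'=(T(l)_*-1-l^{k+1})\xi_{M,L}$ on $Y(L)$ is the restriction of an element of
$H^{k+2}_\cM(W(L),\Q(r))_\Z$.
\end{prop}
\begin{pf}
Put $h=2r-k-2=k+2n+2$, so that our classes lie in $K_h\ot\Q$.

\smallskip\noindent{\bf Step 1 (The open part over $\Z$).}
Let $\cY$ be the regular model of $Y(L)$ over $\Z$ defined by Drinfeld level
structures \cite{KM}, with universal curve $\cE$. At each point of $\cY$ some prime
factor of $M$ is invertible. Hence the two sections defining $\xi_{M,L}$ do not meet
the zero section, and $\xi_{M,L}$ extends to $\cE^k$ over $\cY$ by Theorem \ref{Eis}.
The correspondence $T(l)$ and its universal isogeny extend to finite flat maps of
regular schemes \cite{KM}. So $\xi'$ comes from $K_h(\cE^k)\ot\Q$.

\smallskip\noindent{\bf Step 2 (The cusps over $\Q$).}
By \cite[Theorem 3.1.0]{Sc1} and localization on the connected N\'eron model, there
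is an exact sequence
\[
\Pi_kH^{k+2}_\cM(W(L),\Q(r))\to H^2_\cM(Y(L),\Sym^k\cH(n+2))\to
H^1_\cM(\mathrm{cusps},\Q(n+1)).
\]
Over a given cusp, the curve defining $T(l)$ has two cusps. Both have residue field
$\Q(\zeta_L)$, and both map back identically to the given cusp because
$l\equiv1\bmod L$. At one of them the pull-back has ramification index $l$ and the
isogeny has degree $l$ on ${\mathbb G}_m$. At the other both numbers are $1$. Thus
$T(l)_*$ acts on the last group by $l^{k+1}+1$, and $\xi'$ extends to a class
$\tilde\xi$ on $W(L)$.

\smallskip\noindent{\bf Step 3 (The cusps over $\Z$).}
The compactification of $\cY$ is smooth over $\Z[\zeta_L]$ along the cusps
(\cite[Chapter 10]{KM}), and $\cE$ extends there as the Tate curve with $L$ sides
\cite{Con}. The singularities of its $k$-fold fiber product are the toric
singularities $x_1y_1=\dots=x_jy_j$. Deligne's resolution (\cite[\S2]{Sc1}) blows up
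toric strata, so it is defined over $\Z[\zeta_L]$. We obtain a regular proper flat
model $\cW$ of $W(L)$ containing $\cE^k$. Its reduced boundary
$\cB=\cW\setminus\cE^k$ is stratified by split tori over $\Z[\zeta_L]$ of relative
dimension at most $k$.

Let $v$ be a finite place of $\Q(\zeta_L)$. For a split torus of dimension $d$ over a
finite field, $K'_j\ot\Q=0$ when $j>d$, by Quillen's computation for finite fields.
Since $h-1>k$, localization gives $K'_{h-1}(\cB_v)\ot\Q=0$. Therefore
\[
K'_{h-1}(\cW_v)\ot\Q\longrightarrow K'_{h-1}(\cE^k_v)\ot\Q
\]
is injective. The boundary of $\tilde\xi$ at $v$ maps to zero by Step 1, so it is
zero. As this holds for all $v$, the class $\tilde\xi$ comes from $K_h(\cW)\ot\Q$.
\end{pf}

\subsection{The class attached to $f$}\label{class-sect}
Let $A$ be prime to $N$ and let $a\in\Z/A$. For $A|M$ and $AN|L$ define, as in
\cite[\S5]{Ka},
\[
\rho_a:Y(M,L)\to Y_1(N),\qquad (E,e_1,e_2)\mapsto\bigl(E/C,\tfrac LNe_2\bigr),\quad
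C=\bigl\langle\tfrac MAe_1+a\tfrac LAe_2\bigr\rangle .
\]
On the standard component this is $\tau\mapsto(\tau+a)/A$. We push coefficients
forward along $E\to E/C$. The map $\rho_a$ commutes with $T(d)$ for $(d,M)=1$, and with
$\langle d\rangle$.

Let $\delta$ be the path $\tau=iy$, $0<y<\infty$, on the standard component, with
coefficient $x^k$, where $x\in\cH$ is the period $\tau$. By Poincar\'e duality,
$\rho_{a*}\delta$ defines an element $(2\pi i)^{k+1}\delta_a$ of $V_B(k+1)$. Write
$\delta_a=\delta_a^++\delta_a^-$ with $\delta_a^\pm\in V_B^\pm$.

\begin{lem}\label{choice}
There are $A$, prime to $2N$ and with two distinct prime factors, and $a\in\Z/A$,
such that $\delta_a^\epsilon\neq0$.
\end{lem}
\begin{pf}
Let $A$ be a large power of a product of two distinct primes not dividing $2N$.
For a primitive character $\psi$ modulo $A$, the pairing of
$\sum_a\psi^{-1}(a)\delta_a$ with $f$ is a non-zero multiple of $L(f,\psi,k+1)$.
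It is non-zero by (NV). We have $F_\infty\delta_a=\pm\delta_{-a}$ with a sign
independent of $a$. So the sum lies in $V_B^\epsilon\ot\C$ for one of the two parities
of $\psi$, and both parities occur.
\end{pf}

Fix such $A$ and $a$, and write $\delta^\epsilon_a=c_0u^\epsilon$. Let $\xi_m$ be the
push-forward of $\xi_{Am,ANm}$ to $Y_1(N)\ot\Q(\zeta_m)$ by $\rho_a$ and the Weil
pairing.

The integral part is preserved by correspondences \cite{Sc2}. Apply to the class of
Proposition \ref{integral} the closure of the graph of the map between the open
Kuga--Sato varieties, and then $\Pi_k$. Divide by the degree of $Y(L)\to Y(M,L)$ and
by $a_l-1-l^{k+1}$, which is non-zero by Deligne's bound. We obtain
$\tilde\xi_m\in H_\cM$ with the same regulators in $V$ as $\xi_m$. Define
\begin{equation}\label{xi}
\xi=\pm\,c_0^{-1}\prod_{l|A,\ l\nmid m}P_l(\chi(l)l^n)^{-1}
\sum_{b\in(\Z/m)^\times}\chi(b)\,\sigma_b\tilde\xi_m .
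\end{equation}
The Euler factors are non-zero: for $l\nmid N$ the roots of $P_l$ have absolute value
$l^{-(k+1)/2}$. No Euler factor at a prime dividing $N$ is inverted. If $\chi=1$, then
$m=1$ and the construction does not involve $p$.

\section{Computing the Beilinson regulator}\label{real-sect}
\subsection{Real analytic Eisenstein series}
Let $Y=Y(M,L)$. Locally on $Y(\C)$, write the universal curve as $\C/(\Z\tau+\Z)$ and
put $y=\operatorname{Im}\tau$. Let $x\mapsto x(\tau)=x'\tau+x''$ be the isomorphism
$\cH_\R\cong\C$. The function $Q(x)=|x(\tau)|^2/y$ does not depend on the choice of
$\tau$.

An element of $H^1_\cD(Y_\C,\Sym^j\cH_\R(1))$ is a pair $(\alpha,\beta)$. Here $\beta$
is a holomorphic $1$-form with logarithmic poles and values in $\Fil^0\Sym^j\cH$, and
$\alpha$ is a smooth section of $\Sym^j\cH_\R$ with $d\alpha=\operatorname{Re}\beta$.
A unit $g$ gives $(\log|g|,dg/g)$. Up to sign, the cup product of two pairs is the
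class of
\begin{equation}\label{cup}
i\,(\alpha_1\ot\operatorname{Im}\beta_2-\operatorname{Im}\beta_1\ot\alpha_2).
\end{equation}
See \cite[(2.5)]{DS}.

\begin{lem}\label{Hodge}
Let $(\alpha,\beta)$ be the realization of $\Eis^j(t)$. The analytic continuation of
$G(s)=\sum_{x\in t+\cH_\Z}x^jQ(x)^{-s}$ satisfies $G(s)=-2s\alpha+O(s^2)$ at $s=0$.
\end{lem}
\begin{pf}
For $j=0$ this is Kronecker's second limit formula. Let $j>0$. If $P$ is a homogeneous
polynomial, the theta integral shows that
$\Gamma(s)\sum_{x\in t+\cH_\Z}P(x)Q(x)^{-s}$ is holomorphic at $s=0$. So the series
vanishes there. In particular $G(0)=0$. Put $\alpha_0=-\frac12G'(0)$. Then
$d\alpha_0=\operatorname{Re}\beta_0$, where
\[
\beta_0=\sum_xx^jQ(x)^{-s}\,\partial\log Q(x)\Big|_{s=0}
=-\frac{d\tau}{2iy}\sum_xx^j\,\frac{\overline{x(\tau)}}{x(\tau)}\,Q(x)^{-s}\Big|_{s=0}.
\]
Write $x=x(\tau)X+\overline{x(\tau)}\,\overline X$, where $y\overline X$ is a
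holomorphic generator of $\Fil^0\cH$, and expand $x^j$. The terms involving $X$ have
polynomial coefficients, so they vanish at $s=0$. By the functional equation of the
Kronecker series (\cite[Chapter VIII]{We}), the remaining sum
$\sum\overline{x(\tau)}^{\,j+1}x(\tau)^{-1}Q(x)^{-s}|_{s=0}$ is $y^{j+1}$ times a
holomorphic Eisenstein series of weight $j+2$. Hence $(\alpha_0,\beta_0)$ is a pair of
the above kind.

We compute its residues. The constant Fourier coefficient of $\kappa(G(s))$ is
\[
y^{1-s}\,\frac{\sqrt\pi\,\Gamma(s-\frac12)}{\Gamma(s)}
\sum_{0\neq x'\in t'+\Z}(x')^j|x'|^{1-2s}
=4\pi ys\,\frac{B_{j+2}(\{t'\})}{j+2}+O(s^2).
\]
Since $\log|e^{2\pi i\tau}|=-2\pi y$, the residue of $\kappa(\beta_0)$ is
$B_{j+2}(\{t'\})/(j+2)$. This applies at every cusp. By Theorem \ref{Eis} (2),
$\beta-\beta_0$ is a cusp form. Its real part is exact, so it vanishes by the
Eichler--Shimura isomorphism. Then $\alpha-\alpha_0$ is a flat global section of
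$\Sym^j\cH$, hence zero.
\end{pf}

\subsection{Unfolding}
For $k=n=0$ the following formula corresponds to \cite[Theorem 2.6]{Ka}.

\begin{prop}\label{unfold}
Let $\Theta$ be the $1$-form on $Y(\C)$ with values in $\Sym^k\cH^\vee$ attached to a
holomorphic or antiholomorphic cusp form. Put
\[
Z(s)=\sum_{(d,M)=1}d^{\,n-s}\int_{\delta+(-1)^nF_\infty\delta}T(d)^*\Theta .
\]
Then $Z(0)=0$ and
$\int_{Y(\C)}\reg_\cD(\xi_{M,L})\wedge\Theta=\pm\frac12(2\pi i)^{n+1}Z'(0)$,
with a sign independent of $\Theta$.
\end{prop}
\begin{pf}
The chains and the class $(2\pi i)^{-n-1}\reg_\cD(\xi_{M,L})$ are real. So we may
assume that $\Theta$ is holomorphic. Locally it sends $x^k$ to
$g(\tau)x(\tau)^kd\tau$ for a cusp form $g$. Let
\[
G_1(s)=\sum_{x_1}x_1^{k+n}Q(x_1)^{-s},\qquad G_2(s)=\sum_{x_2}x_2^nQ(x_2)^{-s},
\]
where $x_1,x_2\in\cH_\Z$ satisfy $x_1/M\equiv e_1$ and $x_2/L\equiv e_2$. By Lemma
\ref{Hodge}, $G_i(s)=-2s\alpha_i+O(s^2)$, where $(\alpha_i,\beta_i)$ are the
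realizations of $M^{k+n}\Eis^{k+n}(e_1)$ and $L^n\Eis^n(e_2)$.

We contract products using the integer
$d=\operatorname{Im}(x_1(\tau)\overline{x_2(\tau)})/y$ in place of $x_1\wedge x_2$.
This removes a factor $\pm(2\pi i)^n$. Let $I$ be the resulting integral of \eqref{cup}
against $\Theta$. Only the $(0,1)$-part contributes, and the $(0,1)$-part of
$i\operatorname{Im}\beta_i$ is $-\bar\partial\alpha_i$. By Stokes' theorem and the
rapid decay of $g$,
\[
I=-\int(\alpha_1\,d\alpha_2-d\alpha_1\,\alpha_2)\wedge\Theta
=-2\int\alpha_1\,d\alpha_2\wedge\Theta .
\]
Therefore
\begin{equation}\label{J1}
J(s):=\int_{Y(\C)}G_1(s)\,dG_2(s)\wedge\Theta=-2s^2I+O(s^3).
\end{equation}

For $\operatorname{Re}s$ large, $J(s)$ converges absolutely term by term. It is the
integral of
\[
d^{\,n}\,Q(x_1)^{-s}\,d\bigl(Q(x_2)^{-s}\bigr)\wedge\Theta(x_1^k)
\]
over the covering space of $Y(\C)$ formed by the tuples $(E,e_1,e_2,x_1,x_2)$.
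Consider a component on which $x_1$ and $x_2$ are proportional. It is a quotient of the
upper half plane by translations, on which $Q(x_1)$ and $Q(x_2)$ depend only on $y$ and
$x_1(\tau)$ is constant. Its contribution is zero because $g$ is cuspidal.

A component with $d\neq0$ is identified with the upper half plane by
$w=\operatorname{sgn}(d)\,x_1(\tau)/x_2(\tau)=\varrho e^{i\vartheta}$. On it
\[
Q(x_1)=\frac{|d|\varrho}{\sin\vartheta},\qquad
Q(x_2)=\frac{|d|}{\varrho\sin\vartheta},\qquad \Theta(x_1^k)=\phi(w)dw
\]
with $\phi$ holomorphic. The integrand becomes
\[
s\,d^{\,n}|d|^{-2s}(\sin\vartheta)^{2s}(i-\cot\vartheta)\,
\phi(w)w\,\frac{d\varrho}{\varrho}\wedge d\vartheta .
\]
Both $w=0$ and $w=\infty$ are cusps. By Cauchy's theorem,
$\int_0^\infty\phi(w)w\,d\varrho/\varrho=\int_0^{i\infty}\phi(w)dw$ for every
$\vartheta$. The term with $\cot\vartheta$ then integrates to zero. So the component
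contributes
\[
is\,B(s)\,d^{\,n}|d|^{-2s}\int_0^{i\infty}\phi(w)dw,\qquad
B(s)=\int_0^\pi(\sin\vartheta)^{2s}d\vartheta .
\]

For $d>0$, the lattice $\cH_\Z$ contains $\Z x_1+\Z x_2$ with index $d$. Thus the
components with this $d$ correspond to the subgroups of order $d$ of
$\C/(\Z w+\Z)$ which meet $\langle w/M,1/L\rangle$ trivially. There are none unless
$(d,M)=1$. In that case the paths $w\in i\R_{>0}$ with coefficient $x_1^k$ add up to
$T(d)_*\delta$. Complex conjugation exchanges the components for $d$ and $-d$, and
respects these oriented paths. Hence
\[
J(s)=is\,B(s)Z(2s).
\]
Since $B(0)=\pi$, comparison with \eqref{J1} gives $Z(0)=0$ and $I=-\pi iZ'(0)$.
\end{pf}

\begin{thm}\label{real}
With a suitable sign in \eqref{xi}, we have $R_\infty(\xi)=L'(f,\chi,-n)$.
\end{thm}
\begin{pf}
The space $V(f)_B\ot_F\C$ is spanned by the classes of $f$ and $\overline{f^*}$. On
both, $T(d)^*$ acts by $a_d$. Let $\Theta_0$ be one of them and take
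$(M,L)=(Am,ANm)$. Let $\Theta$ be $\chi(b)\rho_a^*\Theta_0$ on the components where the
Weil pairing of level $m$ is $\zeta_m^b$. An isogeny of degree $d$ raises the Weil
pairing to the $d$-th power, so $T(d)^*\Theta=a_d\chi(d)\Theta$. Hence
\[
Z(s)=L(f,\chi,s-n)\prod_{l|A,\ l\nmid m}P_l(\chi(l)l^{n-s})
\int_{(1+(-1)^n\chi(-1)F_\infty)\rho_{a*}\delta}\Theta_0 .
\]
The class of the last chain is $2(2\pi i)^{k+1}\delta_a^\epsilon$, and
$L(f,\chi,-n)=0$. The identification $\Sym^k\cH=\Sym^k\cH^\vee(k)$ contributes
$(2\pi i)^k$ to the regulator. So Proposition \ref{unfold} gives
\[
\sum_b\chi(b)\reg_\cD(\sigma_b\xi_m)
=\pm(2\pi i)^{k+n+1}L'(f,\chi,-n)\prod_{l|A,\ l\nmid m}P_l(\chi(l)l^n)\;
\delta_a^\epsilon .
\]
Now use \eqref{xi}.
\end{pf}

\section{Computing the $p$-adic regulators}\label{padic-sect}
\subsection{Comparison with Kato's zeta elements}
Let $H^1_\Iw$ denote Iwasawa cohomology along the tower of $p$-power roots of unity.
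For $z\in H^1_\Iw(\Q,V_p(k+2))$, or its local analogue, let $z_{n,\nu}$ be the
component over the $p^\nu$-th cyclotomic field of $z\ot(\zeta_{p^h})_h^{\ot n}$. Put
\[
z(n,\chi)=\sum_{b\in(\Z/p^\nu)^\times}\chi(b)\sigma_bz_{n,\nu},
\quad\text{so that}\quad (\sigma_cz)(n,\chi)=c^{-n}\chi(c)^{-1}z(n,\chi).
\]
Fix $c>1$ with $c\equiv1\bmod 6pANm$. For $p|M$, Kato \cite[\S8]{Ka} considers the
class
\begin{equation}\label{Katoclass}
\varprojlim_h\Tr_{Y(Mp^h,Lp^h)/Y(M,L)}
\bigl({}_c\theta(e_1)\cup{}_c\theta(e_2)\ot(Me_1)^k\ot(Me_1\wedge Le_2)^n\bigr).
\end{equation}
Take $(M,L)=(Ap^j,ANp^j)$ for $j\geq1$ and push forward by $\rho_a$. For $n=0$ this
gives an element ${}_cz\in H^1_\Iw(\Q,V_p(k+2))$, and for general $n$ it gives
$\pm{}_cz_{n,j}$.

\begin{thm}[{Kato \cite[Theorem 12.5, Lemma 13.10]{Ka}}]\label{Kato}
Kato's zeta elements for $f^*$, twisted by $k+2$, form a linear map $u\mapsto z_u$ from
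$V_p$ to $H^1_\Iw(\Q,V_p(k+2))$. They satisfy
$z_{F_\infty u}=(-1)^{k+1}\sigma_{-1}z_u$ and
\[
{}_cz=\pm(c^2-c^{-k}\sigma_c)(c^2-\sigma_c)
\prod_{l|A,\ l\neq p}P_l(\sigma_l^{-1})\,z_{\delta_a}.
\]
\end{thm}
By the first relation, $z_u(n,\chi)$ depends only on the component of $u$ of sign
$\epsilon$. Put $z_f=z_{u^++u^-}$.

\begin{thm}\label{etale}
For every prime $p$, whatever the reduction of $f$ at $p$,
\[
P_p(\chi(p)p^n)\,\reg_\et(\xi)=\pm z_f(n,\chi).
\]
\end{thm}
\begin{pf}
If $p|M$, then $Y(Mp^h,Lp^h)$ is the fiber product over $Y(M,L)$ of the schemes
$\{p^hs_1=e_1\}$ and $\{p^hs_2=e_2\}$. By the projection formula and Theorem
\ref{Eis} (3), the class \eqref{Katoclass} is
$\pm(c^2-c^{-k-n})(c^2-c^{-n})\,\xi_{M,L}$ for the levels used below. These two
factors cancel the corresponding ones in Theorem \ref{Kato}.

If $m>1$, take $M=Am$. We obtain
\[
\sum_b\chi(b)\sigma_b\,\reg_\et(\xi_m)
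=\pm c_0\prod_{l|A,\ l\neq p}P_l(\chi(l)l^n)\,z_f(n,\chi).
\]
This is the assertion, since $\chi(p)=0$. If $m=1$, take $M=Ap$ and corestrict to
$\Q$. The right hand side has the same form. By Lemma \ref{norm}, the left hand side
becomes $\reg_\et(\xi_1)$ if $p|A$, and $P_p(p^n)\reg_\et(\xi_1)$ if $p\nmid A$.
In both cases the assertion follows from \eqref{xi}.
\end{pf}

\subsection{Perrin-Riou's map}
Let $\mathscr R$ be the Robba ring over $K$. Pairing with $v_\gamma$ is a morphism of
$(\varphi,\Gamma)$-modules $D^\dagger_{\mathrm{rig}}(V_p(k+1))\to{\mathscr R}e$, where
$\Gamma$ fixes $e$ and $\varphi(e)=\gamma^{-1}e$. After a twist by $-1$, an element
$z\in H^1_\Iw(\Q_p,V_p(k+2))$ therefore gives an element
$ge\in({\mathscr R}e)^{\psi=1}$. Let $\cL_\gamma(z)$ be the distribution on
$\Z_p^\times$ whose Amice transform is $(1-\gamma^{-1}\varphi)g$. This is the
$v_\gamma$-component of Perrin-Riou's map (\cite{PR1}, \cite[Theorem 16.4]{Ka}).

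\begin{thm}\label{PR}
\begin{enumerate}
\item Outside the case \eqref{exc}, for every $z$,
\[
P_p(\chi(p)p^n)\int\chi^{-1}(x)x^{-n-1}d\cL_\gamma(z)
=\pm\frac1{n!}\,{\mathcal E}_\gamma(\chi,-n)\,
\langle\log z(n,\chi),v_\gamma\rangle .
\]
\item If $\gamma$ is admissible, then
$\cL_\gamma(z_f)=\pm\langle\eta,v_\gamma\rangle\mu_\gamma$ on the even functions and
on the odd functions.
\end{enumerate}
\end{thm}
\begin{pf}
Both statements are known. Since $\exp$ is functorial, (1) is the explicit reciprocity
law for the crystalline module ${\mathscr R}e$. See \cite[Theorem II.3]{Ber}, and
\cite[\S3]{Na} for $(\varphi,\Gamma)$-modules. For $\chi=1$ the quotient
${\mathcal E}_\gamma(1,-n)/P_p(p^n)$ is the usual factor
$(1-\Phi)(1-p^{-1}\Phi^{-1})^{-1}$, evaluated at $\Phi=\gamma^{-1}p^{-n-1}$.

For $\ord_p(\gamma)<k+1$, (2) is \cite[Theorem 16.6]{Ka}. For the critical slope it is
\cite[Theorem 1.2.1]{Ha}. When $p\geq5$ it also follows from
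\cite[Theorem A (ii)(c)]{BB}, which says that the image of a suitable Beilinson--Kato
class is $\mu_\gamma$, up to non-zero constants and Euler factors at the primes
dividing $N$. Indeed, $H^1_\Iw(\Q,V_p(k+2))$ is torsion free of rank one
(\cite[Theorem 12.4]{Ka}). So on each disc of characters,
$\cL_\gamma(z_f)/\mu_\gamma$ is a quotient of Iwasawa functions. By
\cite[Theorems 12.5, 16.4]{Ka}, \eqref{interp} and (NV), it takes the value
$\pm\langle\eta,v_\gamma\rangle$ at infinitely many characters. Hence it is constant.
\end{pf}

\subsection{Split multiplicative reduction}
In the case \eqref{exc} we have $P_p(1)=0$, and Theorem \ref{etale} says nothing about
$\xi$. We recover $\xi$ by means of auxiliary primes $l$ modulo which $p$ has order
divisible by a high power of $p$. The device is modelled on the proof of the
congruences satisfied by an Euler system (\cite[Chapter IV]{Ru}).

\begin{prop}\label{split}
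In the case \eqref{exc}, the class $\reg_\et(\xi)$ is in the image of $\exp$, and
\[
\int x^{-1}d\cL_\gamma(z_f)=\pm(1-p^{-1})\langle\log(\xi),v_\gamma\rangle .
\]
\end{prop}
\begin{pf}
Here $p|N$, so $p\nmid A$. The vector $v_\gamma$ spans the Galois invariants of
$V(f)_p$ over $\Q_p$. Pairing with it gives an exact sequence of local representations
\begin{equation}\label{Tate}
0\longrightarrow K(2)\longrightarrow V_p(2)\longrightarrow K(1)\longrightarrow0 .
\end{equation}
Let $\cO$ be the ring of integers of $K$. Scale $v_\gamma$ so that the integral
cohomology of $Y_1(N)$ maps into $\cO(1)$.

\smallskip\noindent{\bf Step 1 (Norm relations).}
Let $l\nmid cAN$ be a prime, let $j\in\{1,l\}$ and $h\geq0$. Push the symbol
$\{{}_c\theta(e_1),{}_c\theta(e_2)\}\in K_2(Y(Ajp^h,ANjp^h))$ forward by $\rho_a$, and
apply \eqref{Tate} to its \'etale class. We obtain
\[
x_{j,h}\in H^1(\Q(\zeta_{jp^h})\ot\Q_p,\cO(1)).
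\]
The element $x_{1,0}$ is the image of $(c^2-1)^2\xi_1$, and $x_1=(x_{1,h})_{h\geq1}$
is the image of ${}_cz$. By \cite[Propositions 2.3, 2.4]{Ka}, the system
$x_j=(x_{j,h})_{h\geq1}$ is norm compatible, and
\begin{equation}\label{ES}
\cor(x_{j,1})=(1-\sigma_p^{-1})x_{j,0},\qquad
\cor(x_{l,h})=P_l(\sigma_l^{-1})x_{1,h}.
\end{equation}
The first corestriction removes $p$ from the level, and the second removes $l$.
As $\sigma_p$ fixes each place above $p$, the first relation shows that $x_j$ has
valuation zero at each such place. So $x_j$ is a system of units, with coefficients in
$\cO$.

\smallskip\noindent{\bf Step 2 (Coleman power series).}
Let $x$ be a norm compatible system of principal units in the cyclotomic tower of an
unramified extension of $\Q_p$. Let $C(x)$ be the constant term of its Coleman power
series \cite{Col}. We extend $C$ linearly and write it additively. It commutes with
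norms between unramified fields, and it is invariant under the cyclotomic Galois group.
The norm equation of the power series, evaluated at $0$, says that
$(1-\sigma_p^{-1})C(x)$ is the norm of $x$ to the base field.
Put $\Delta_j=x_{j,0}-C(x_j)$. By \eqref{ES},
\[
\sigma_p\Delta_l=\Delta_l,\qquad \cor(\Delta_l)=P_l(1)\Delta_1 .
\]
Let $o_l$ be the order of $p$ modulo $l$, which is the local degree of $\Q(\zeta_l)$
at $p$. Since $\cO(1)$ has no invariants over a finite extension of $\Q_p$, each local
component of $\Delta_l$ is restricted from $\Q_p$. Therefore
\begin{equation}\label{div}
P_l(1)\Delta_1\in o_l\,H^1(\Q_p,\cO(1)).
\end{equation}

\smallskip\noindent{\bf Step 3 (Choice of $l$).}
Let $G$ be the absolute Galois group of $\Q(\zeta_{p^\infty})$. The open set of
$\sigma\in G$ with $\det(1-\sigma^{-1}|V(f)_p)\neq0$ is non-empty. Otherwise the
absolute Galois group of $\Q(\zeta_{Np^\infty})$, on which the determinant is trivial,
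would act unipotently. It would then act trivially by Clifford's theorem, contradicting
the absolute irreducibility of $V(f)_p$. On the other hand, the Kummer character
$G\to\Z_p(1)$ of the number $p$ has infinite image, so its kernel has empty interior.
Hence there are $\sigma\in G$ and $b\geq1$ such that
$\det(1-\sigma^{-1}|V(f)_p)\neq0$ and $\sigma$ moves $p^{1/p^b}$.

For each large $h$, Chebotarev's theorem gives a prime $l\nmid cAN$ whose Frobenius
agrees with $\sigma$ on $\Q(\zeta_{p^h},p^{1/p^b})$ and on a lattice of $V(f)_p$
modulo $p^h$. Then $\ord_pP_l(1)$ is independent of $h$. Moreover
$l\equiv1\bmod p^h$ and $p$ is not a $p^b$-th power modulo $l$, so $p^{h-b}$ divides
$o_l$. Letting $h\to\infty$ in \eqref{div}, we find that $\Delta_1$ is torsion.

\smallskip\noindent{\bf Step 4 (Conclusion).}
Thus $x_{1,0}=C(x_1)$ in $H^1(\Q_p,K(1))$, and in particular $x_{1,0}$ is a unit.
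The exponential of $K(1)$ maps onto the units, and that of $K(2)$ is bijective. So
\eqref{Tate} shows that $\reg_\et(\xi_1)$ is in the image of $\exp$, and
\[
(c^2-1)^2\langle\log(\xi_1),v_\gamma\rangle=\pm\log_pC(x_1).
\]
If $g$ is the Coleman power series of $x_1$, then $x_1$ corresponds to
$\pm\partial\log g\in{\mathscr R}^{\psi=1}$, where $\partial=(1+T)\,d/dT$
(\cite[\S V.3]{CC}). Hence $x^{-1}\cL_\gamma({}_cz)$ has Amice transform
$\pm(1-p^{-1}\varphi)\log g$. Evaluating at $T=0$ gives
\[
\int x^{-1}d\cL_\gamma({}_cz)=\pm(1-p^{-1})\log_pC(x_1).
\]
By Theorem \ref{Kato}, the left hand side is
$\pm(c^2-1)^2c_0\prod_{l|A}P_l(1)\int x^{-1}d\cL_\gamma(z_f)$.
The proposition now follows from \eqref{xi}.
\end{pf}

\subsection{Proofs of Theorems \ref{main} and \ref{intro1}}
Take the class \eqref{xi}. It is integral by Proposition \ref{integral}, and
$R_\infty(\xi)=L'(f,\chi,-n)$ by Theorem \ref{real}. Outside the case \eqref{exc} we
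have $P_p(\chi(p)p^n)\neq0$, because a non-zero reciprocal root of $P_p$ has absolute
value $p^{(k+1)/2}$, or else equals $a_p$ and has absolute value $p^{k/2}$.
Substitute Theorem \ref{etale} in Theorem \ref{PR} (1) and cancel this factor. We get
\[
\int\chi^{-1}(x)x^{-n-1}d\cL_\gamma(z_f)
=\pm\frac1{n!}\,{\mathcal E}_\gamma(\chi,-n)\langle\log(\xi),v_\gamma\rangle .
\]
In the case \eqref{exc} the same formula is Proposition \ref{split}.
Theorem \ref{main} now follows from Theorem \ref{PR} (2).

\medskip

For Theorem \ref{intro1}, let $f$ be the newform of $E$ and let $\pi:X_1(N)\to E$ be a
modular parametrization. Then $\pi_*$ identifies $V$ with $H^1(E)$ in all realizations.
It commutes with the regulators and preserves integrality. Take for $\eta$ the N\'eron
differential, and for $u^\pm$ the basis dual to generators of $H_1(E(\C),\Z)^\pm$. The
periods, the $p$-adic $L$-functions and the regulators are then those of
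\cite[\S3.4]{AC}, by Remark \ref{compare}. So $\pi_*\xi$ is the required class.
\hfill$\square$

\section{Non-vanishing of the $p$-adic regulators}\label{nv-sect}
We prove Theorem \ref{intro2}. By Theorem \ref{main}, the question is whether
$\int x^{-n-1}d\mu_\gamma$ vanishes.

\subsection{A fixed prime}
The Mellin transform of $\mu_\gamma$ is analytic on the finitely many open discs of
characters of $\Z_p^\times$. By \eqref{interp} and (NV), it is not identically zero on
any of them. The characters $x^{-n-1}$ lie in closed subdiscs, where a non-zero
analytic function has finitely many zeros. This proves (1).\hfill$\square$

\subsection{Large primes}
The argument imitates the classical bound for the index of irregularity of a prime.
Let $\lambda:\Q/\Z\to\Q$ be the sum of the two normalized modular symbols of $E$, so
that (\cite{MTT})
\[
\mu_\gamma(b+p^h\Z_p)=\gamma^{-h}\lambda(b/p^h)-\gamma^{-h-1}\lambda(b/p^{h-1}).
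\]
By Manin's continued fraction argument, $\lambda$ has a common denominator $D$, and
$\lambda(b/p)=O(\log p)$. Let $p\nmid 6DN$. For a character $\psi$ modulo $p$ put
\[
\Lambda(\psi)=D\sum_{b\in(\Z/p)^\times}\psi(b)\lambda(b/p)
\in\Z[\zeta_{p-1}]\subset\Z_p .
\]
For $\psi\neq1$ this is a non-zero multiple of $L(E,\psi^{-1},1)$. Chinta \cite{Ch}
proved that the analytic rank of $E$ over $\Q(\zeta_p)$ is $O(p^{7/8+\varepsilon})$.
So $\Lambda(\psi)=0$ for only $o(p)$ characters. The product $\Pi$ of the non-zero
$\Lambda(\psi)$ is Galois invariant, hence a non-zero integer. By the inequality of the
means and Parseval's formula,
\[
\Pi^2\leq\prod_\psi(1+|\Lambda(\psi)|^2)
\leq\Bigl(1+D^2\sum_b\lambda(b/p)^2\Bigr)^{p-1}\leq p^{(1+o(1))p}.
\]
Thus $\ord_p\Pi\leq(\frac12+o(1))p$. It follows that $\Lambda(\psi)\in\Z_p^\times$ for
at least $(\frac12-o(1))p$ non-trivial characters $\psi$.

Suppose that $\psi=\omega^{-n-1}$ is one of them. Put $g(x)=x^{-n-1}$ and
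$t=\ord_p(\gamma)<1$. The integral $\int g\,d\mu_\gamma$ is the limit of the Riemann
sums $S_h$ of level $p^h$. At level $p$ we use Teichm\"uller representatives, so that
$S_1=\gamma^{-1}\Lambda(\psi)/D$ has valuation $-t$. From a representative $b$ at level
$p^h$ we pass to the representatives $b+jp^h$, $0\leq j<p$. Then
\[
g(b+jp^h)-g(b)\in p^h\Z_p,\qquad
\sum_j\bigl(g(b+jp^h)-g(b)\bigr)\in p^{h+1}\Z_p .
\]
The formula for $\mu_\gamma$ now gives
\[
\ord_p(S_{h+1}-S_h)\geq\min\{h-(h+1)t,\ h+1-(h+2)t\}>-t .
\]
Hence the integral has valuation $-t$ and is non-zero. This proves (2).
\hfill$\square$

\begin{thebibliography}{MTT}
\bibitem[AV]{AV} Y. Amice and J. V\'elu, Distributions $p$-adiques associ\'ees aux
s\'eries de Hecke. Ast\'erisque 24--25 (1975).
\bibitem[AC]{AC} M. Asakura and M. Chida, A numerical approach toward the $p$-adic
Beilinson conjecture for elliptic curves over $\Q$, with an appendix by F. Brunault.
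arXiv:2003.08888.
\bibitem[BK]{BK} K. Bannai and G. Kings, $p$-adic Beilinson conjecture for ordinary
Hecke motives associated to imaginary quadratic fields. arXiv:1006.2997.
\bibitem[Bei]{Bei} A. Beilinson, Higher regulators of modular curves.
Contemp. Math. 55, Part I (1986).
\bibitem[BL]{BL} A. Beilinson and A. Levin, The elliptic polylogarithm.
Proc. Sympos. Pure Math. 55, Part 2 (1994).
\bibitem[Bel]{Bel} J. Bella\"iche, Critical $p$-adic $L$-functions.
Invent. Math. 189 (2012).
\bibitem[BB]{BB} D. Benois and K. B\"uy\"ukboduk, Interpolation of Beilinson--Kato
elements and $p$-adic $L$-functions. Ann. Math. Qu\'e. 46 (2022).
\bibitem[Ber]{Ber} L. Berger, Bloch and Kato's exponential map: three explicit
formulas. Doc. Math., Extra Volume Kato (2003).
\bibitem[BD]{BD} M. Bertolini and H. Darmon, Kato's Euler system and rational points on
elliptic curves I: a $p$-adic Beilinson formula. Israel J. Math. 199 (2014).
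\bibitem[Bes]{Bes} A. Besser, Syntomic regulators and $p$-adic integration I.
Israel J. Math. 120 (2000).
\bibitem[Br]{Br} F. Brunault, R\'egulateurs $p$-adiques explicites pour le $K_2$ des
courbes elliptiques. Publ. Math. Besan\c{c}on (2010).
\bibitem[CC]{CC} F. Cherbonnier and P. Colmez, Th\'eorie d'Iwasawa des
repr\'esentations $p$-adiques d'un corps local. J. Amer. Math. Soc. 12 (1999).
\bibitem[Ch]{Ch} G. Chinta, Analytic ranks of elliptic curves over cyclotomic fields.
J. Reine Angew. Math. 544 (2002).
\bibitem[Col]{Col} R. Coleman, Division values in local fields.
Invent. Math. 53 (1979).
\bibitem[Con]{Con} B. Conrad, Arithmetic moduli of generalized elliptic curves.
J. Inst. Math. Jussieu 6 (2007).
\bibitem[DS]{DS} C. Deninger and A. Scholl, The Beilinson conjectures. In:
$L$-functions and arithmetic, London Math. Soc. Lecture Note Ser. 153 (1991).
\bibitem[Ge]{Ge} M. Gealy, On the Tamagawa number conjecture for motives attached to
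modular forms. Thesis, California Institute of Technology (2006).
\bibitem[Ha]{Ha} D. Hansen, Iwasawa theory of overconvergent modular forms, I: Critical
$p$-adic $L$-functions. arXiv:1508.03982.
\bibitem[HK]{HK} A. Huber and G. Kings, Polylogarithm for families of commutative group
schemes. J. Algebraic Geom. 27 (2018).
\bibitem[Ka]{Ka} K. Kato, $p$-adic Hodge theory and values of zeta functions of modular
forms. Ast\'erisque 295 (2004).
\bibitem[KM]{KM} N. Katz and B. Mazur, Arithmetic moduli of elliptic curves.
Ann. of Math. Stud. 108 (1985).
\bibitem[Ki]{Ki} G. Kings, Eisenstein classes, elliptic Soul\'e elements and the
$\ell$-adic elliptic polylogarithm. London Math. Soc. Lecture Note Ser. 418 (2015).
\bibitem[KLZ]{KLZ} G. Kings, D. Loeffler and S. Zerbes, Rankin--Eisenstein classes and
explicit reciprocity laws. Camb. J. Math. 5 (2017).
\bibitem[MTT]{MTT} B. Mazur, J. Tate and J. Teitelbaum, On $p$-adic analogues of the
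conjectures of Birch and Swinnerton-Dyer. Invent. Math. 84 (1986).
\bibitem[Na]{Na} K. Nakamura, Iwasawa theory of de Rham $(\varphi,\Gamma)$-modules over
the Robba ring. J. Inst. Math. Jussieu 13 (2014).
\bibitem[Ni]{Ni} M. Niklas, Rigid syntomic regulators and the $p$-adic $L$-function of
a modular form. Thesis, Universit\"at Regensburg (2010).
\bibitem[PR1]{PR1} B. Perrin-Riou, Th\'eorie d'Iwasawa des repr\'esentations
$p$-adiques sur un corps local. Invent. Math. 115 (1994).
\bibitem[PR2]{PR2} B. Perrin-Riou, Fonctions $L$ $p$-adiques des repr\'esentations
$p$-adiques. Ast\'erisque 229 (1995).
\bibitem[PS]{PS} R. Pollack and G. Stevens, Critical slope $p$-adic $L$-functions.
J. Lond. Math. Soc. 87 (2013).
\bibitem[RJ]{RJ} J. Rodrigues Jacinto, $(\varphi,\Gamma)$-modules de de Rham et
fonctions $L$ $p$-adiques. Algebra Number Theory 12 (2018).
\bibitem[Ru]{Ru} K. Rubin, Euler systems. Ann. of Math. Stud. 147 (2000).
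\bibitem[Sa]{Sa} T. Saito, Modular forms and $p$-adic Hodge theory.
Invent. Math. 129 (1997).
\bibitem[SS]{SS} N. Schappacher and A. Scholl, Beilinson's theorem on modular curves.
In: Beilinson's conjectures on special values of $L$-functions, Perspect. Math. 4
(1988).
\bibitem[Sc1]{Sc1} A. Scholl, Motives for modular forms. Invent. Math. 100 (1990).
\bibitem[Sc2]{Sc2} A. Scholl, Integral elements in $K$-theory and products of modular
curves. In: The arithmetic and geometry of algebraic cycles (Banff, 1998), Kluwer
(2000).
\bibitem[Vi]{Vi} M. Vishik, Nonarchimedean measures associated with Dirichlet series.
Mat. Sb. 99 (1976).
\bibitem[We]{We} A. Weil, Elliptic functions according to Eisenstein and Kronecker.
Springer (1976).
\end{thebibliography}
\end{document}
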